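\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\im}{\mathrm{i}}

\title{Quadratic Independence Fools Every Function of Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that $k$-wise independence determines the joint law of any $m$ halfspaces up to total variation distance $O(m/\sqrt k)$. Hence $O(m^2/\eps^2)$-wise independence $\eps$-fools every Boolean function of $m$ halfspaces, and this is optimal up to the constant. Over $\bits^n$, the best earlier bound we know of for this class is exponential in $m$.

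The theorem holds for every product distribution, with an absolute constant. Nothing is assumed about the weights, moments or smallest atoms of the coordinates. For Gaussian inputs it suffices to match moments up to degree $k$.

The proof builds a \emph{signed coupling} between the product distribution and an arbitrary $k$-wise independent one. This coupling does not depend on the halfspaces, and it crosses each of them with weight $O(1/\sqrt k)$ in cut norm. The statement is an analogue for bounded independence of Peres's noise sensitivity theorem. Like that theorem, it passes from one halfspace to many by a union bound.
\end{abstract}

\section{Introduction}

How much independence is needed to fool a test built out of several threshold functions? A \emph{halfspace} on $\bits^n$ is a function $h(x)=\one[\ip wx\ge\theta]$. A \emph{function of $m$ halfspaces} has the form $g(h_1(x),\dots,h_m(x))$, where $g$ is arbitrary. Examples include polytopes with $m$ facets and depth-two threshold circuits with $m$ bottom gates. The class has been studied at length in pseudorandomness \cite{DKN10,GOWZ10} and in learning theory \cite{KOS04,GKK23,KSV26}.

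We work in a more general setting. Let $\mu=\mu_1\times\dots\times\mu_n$ be any product probability measure on $\Omega=\Omega_1\times\dots\times\Omega_n$. A probability measure $\nu$ on $\Omega$ is \emph{$k$-wise independent} if it has the same marginal as $\mu$ on every set of at most $k$ coordinates. It \emph{$\eps$-fools} $F$ if $|\E_\nu F-\E_\mu F|\le\eps$. A halfspace on $\Omega$ is a function
\[
h(x)=\one\Big[\sum_{i=1}^n\ell_i(x_i)\ge0\Big],
\]
where the $\ell_i:\Omega_i\to\R$ are arbitrary measurable functions.

\medskip
\noindent\textbf{Our Results.} We determine, up to a constant factor, the independence needed to fool functions of $m$ halfspaces.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\mu$ be a product measure and let $\nu$ be $k$-wise independent. Let $h_1,\dots,h_m$ be halfspaces, where $h_j$ involves at most $r_j\ge1$ coordinates. Then for every $g:\{0,1\}^m\to[0,1]$,
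\[
\big|\E_\nu\, g(h_1,\dots,h_m)-\E_\mu\, g(h_1,\dots,h_m)\big|
\;\le\;\frac Ck\sum_{j=1}^m\sqrt{\min\{r_j,k\}}\;\le\;\frac{Cm}{\sqrt k}.
\]
In particular, $O(m^2/\eps^2)$-wise independence $\eps$-fools every function of $m$ halfspaces.
\end{theorem}

The standard parity example shows that the bound $m/\sqrt k$ is tight (Section~\ref{sec:lower}). We list three consequences.

First, a depth-two circuit with an arbitrary top gate, $m$ threshold gates at the bottom and $W$ wires entering those gates is $\eps$-fooled by $O(\min\{m^2/\eps^2,\sqrt{mW}/\eps\})$-wise independence. The second bound follows from $\sum_j\sqrt{r_j}\le\sqrt{mW}$.

Second, on $\bits^n$ every function of $m$ halfspaces has $\eps$-sandwiching polynomials of degree $O(m^2/\eps^2)$ (Corollary~\ref{cor:sandwich}). This degree governs the running time of moment-matching algorithms for testable learning \cite{GKK23}.

Third, let $p$ be a polynomial of degree $d$ that is a product of univariate polynomials in linear forms. The sign of $p$ is a function of at most $2d$ halfspaces, so it is $\eps$-fooled by $O(d^2/\eps^2)$-wise independence under every product distribution.

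For ordinary halfspaces in Gaussian space, the same bound holds when $\nu$ only matches the moments of $\mu$ up to degree $k$ (Theorem~\ref{thm:gauss}).

We do not settle the corresponding question for general polynomial threshold functions (PTFs), namely whether $O(d^2/\eps^2)$-wise independence fools every PTF of degree $d$. Our theorem gives this only for the special polynomials above, and it does not cover general degree-$2$ PTFs.

\medskip
\noindent\textbf{Motivation and Related Work.} Diakonikolas, Gopalan, Jaiswal, Servedio and Viola \cite{DGJSV10} proved that $\tO(1/\eps^2)$-wise independence fools one halfspace on the cube, following work on the majority function \cite{BGP07}. Diakonikolas, Kane and Nelson \cite{DKN10} treated degree-$2$ PTFs and intersections. For intersections of $m$ halfspaces they obtained $O(m^4/\eps^2)$ in Gaussian space and a polynomial bound on the cube.

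Gopalan, O'Donnell, Wu and Zuckerman \cite{GOWZ10} considered decision trees of size $s$ and depth $m$ whose queries are halfspaces. For discrete product distributions with smallest atom $\alpha$, their bound is $\tO(m^4s^2/\eps^2)\cdot\mathrm{poly}(1/\alpha)$. A general function of $m$ halfspaces has $s=2^m$. In Gaussian space, Klivans, Stavropoulos and Vasilyan \cite{KSV26} recently brought the sandwiching degree of this class down to $\tO(m^5)$ at constant error. Their result extends to other distributions with light tails and anticoncentrated boundaries.

The closest work in technique is that of Diakonikolas and Kane \cite{DK26}, who show that $\tO(d^2/\eps^2)$ matching moments fool Gaussian PTFs of degree $d$. They apply a compactly supported function of the Ornstein--Uhlenbeck operator to indicators of sets, and evaluate the resulting polynomials under $\nu$. They also sketch a summation over dyadic distances to the boundary. Both devices appear in our proof. Their analysis rests on finite propagation speed for the Gaussian wave equation and on Gaussian anticoncentration. We expect that it can be adapted to functions of Gaussian halfspaces, with logarithmic losses. To handle discrete and heavy-tailed coordinates we use a commutator estimate instead.

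Generators designed for these classes have much shorter seeds than bounded independence provides \cite{GOWZ10,OST22}, and we do not improve on them. Our theorem concerns \emph{all} $k$-wise independent distributions, which is what sandwiching polynomials and their applications require.

\section{Notation}\label{sec:notation}

The letter $C$ denotes an absolute constant that may change from line to line. Replacing $x_i$ by the vector of its $m$ contributions to the halfspaces, we may assume that $\Omega_i=\R^m$. We use this only to know that $L^2(\mu)$ is separable. All $L^2$ spaces are complex, with $\ip ba=\E[\bar b\,a]$. Throughout, $a$ is a function on $(\Omega,\mu)$ and $b$ is a function on $(\Omega,\nu)$, and $\|a\|$, $\|b\|$ are their $L^2$ norms in these respective spaces. We identify a function with the operator of multiplication by it, and write $[A,B]=AB-BA$.

Let $E_i$ be the operator on $L^2(\mu)$ that averages over coordinate $i$. We use the Hoeffding decomposition $L^2(\mu)=\bigoplus_{S\subseteq[n]}H_S$, where $H_S$ is the range of $\prod_{i\in S}(I-E_i)\prod_{i\notin S}E_i$; see \cite[Chapter 8]{OD14}. Put
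\[
H_j=\bigoplus_{|S|=j}H_S,\qquad V_j=H_0\oplus\dots\oplus H_j .
\]
Thus $V_j$ consists of the sums of square-integrable functions of at most $j$ coordinates. For a real sequence $f$, let $f(M)$ be the operator that multiplies $H_j$ by $f(j)$.

A function $\ell(x)=\sum_i\ell_i(x_i)$, with $\ell_i$ real, is called \emph{additive}. Let $\Delta_i=\ell_i(X_i)-\ell_i(X_i')$, where $X_i,X_i'\sim\mu_i$ are independent. For $t>0$ define
\begin{equation}\label{eq:s}
s(t)=\sum_{i=1}^n\E\min\{1,\Delta_i^2/t^2\}.
\end{equation}
Informally, $s(t)$ is the number of coordinates that matter at scale $t$. The function $s$ is continuous and non-increasing, it tends to $0$ as $t\to\infty$, and
\begin{equation}\label{eq:doubling}
s(t/\lambda)\le\lambda^2s(t)\qquad\text{for }\lambda\ge1 .
\end{equation}
We write $s_0=\lim_{t\downarrow0}s(t)$. If $\ell$ involves at most $r$ coordinates, then $s_0\le r$. We need one classical inequality, whose short proof is recalled in Appendix~\ref{sec:esseen}.

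\begin{fact}[Esseen \cite{Ess68}]\label{fact:esseen}
If $s(t)>0$, then $\mu(|\ell|\le t)\le C/\sqrt{s(t)}$.
\end{fact}

\section{Overview of our proof of Theorem~\ref{thm:main}}

Earlier proofs for functions of halfspaces construct an approximating polynomial for the whole function. One can multiply approximators for the individual halfspaces, as in \cite{GOWZ10}. But each factor then needs error $\eps/m$, and so degree $m^2/\eps^2$, and the product has degree at least $m^3/\eps^2$. Alternatively one can approximate a region of $\R^m$, as in \cite{DKN10,KSV26}, and pay for its dimension. We avoid both losses by never combining polynomials.

\subsection{Signed couplings}

Peres \cite{Per04} proved that resampling each coordinate with probability $1/k$ changes the value of a halfspace with probability $O(1/\sqrt k)$. By a union bound, any function of $m$ halfspaces changes with probability $O(m/\sqrt k)$ \cite{KOS04}. Theorem~\ref{thm:main} would follow in the same way if $\mu$ and $\nu$ had a coupling that behaved like this noise.

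No such coupling exists in general. For example, $\nu$ may be supported on a linear code that is far from most points of the cube. We therefore allow negative weights. Our coupling is an operator $T:L^2(\mu)\to L^2(\nu)$ that damps high degrees smoothly and then reads the resulting low-degree function under $\nu$. On a finite space, think of $\ip{\one_x}{T\one_y}$ as the weight of the pair $(x,y)$. These weights have marginals $\nu$ and $\mu$.

The weights may be very large in absolute value, so we measure them in cut norm. We prove that $|\ip b{Ta}|=O(1/\sqrt k)$ whenever $|a|,|b|\le1$ and $a,b$ are supported on opposite sides of a halfspace. This is enough for a union bound. We sort pairs $(x,y)$ by the first halfspace that separates them, and express agreement on the earlier halfspaces by multiplying $a$ and $b$ by common random signs.

\subsection{Our Approach}

It remains to treat a single halfspace $\one[\ell\ge0]$. We show that $T$ moves $\ell$ by more than $t$ with weight about $s(t)/k$, as true noise would.

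The event $|\ell(x)-\ell(y)|\ge t$ can be detected by averaging $1-\cos\omega(\ell(x)-\ell(y))$ over frequencies $\omega$ of order $1/t$. For this we use the one-dimensional FT-mollifier of \cite{KNW10,DKN10}. The phase $e^{\im\omega\ell}$ has high degree, so $k$-wise independence says nothing about it directly. However, the phase is unchanged if each summand of $\omega\ell$ is reduced modulo $2\pi$, a familiar step in Littlewood--Offord theory. After this reduction it equals $e^{\im u}$, up to a constant factor, where $u$ is additive with bounded summands and variance about $s(t)$.

We then differentiate twice along the path $e^{\im\tau u}Te^{-\im\tau u}$. The second derivative is a double commutator of $T$ with $u$, conjugated by unitary operators. The commutator involves only low-degree functions, so it can be computed under $\mu$. The reduction modulo $2\pi$ removes any need for a regularity assumption or a critical index, and it is why arbitrary marginals cost nothing.

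Finally we sum over scales. The slab $|\ell|\le t$ with $s(t)=4^j$ has measure $O(2^{-j})$, so it contributes $O(2^{-j}\cdot4^j/k)$. This is a geometric series, and it ends at $4^j\approx k$.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:coupling} defines the coupling and proves the commutator estimate. Section~\ref{sec:separated} applies it to separated sets. Section~\ref{sec:one} treats one halfspace, and Section~\ref{sec:many} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:further} contains the Gaussian version and the lower bound.

\section{A signed coupling}\label{sec:coupling}

Theorem~\ref{thm:main} is trivial for $k<6$. From now on $k\ge6$ and
\[
K=\lfloor k/2\rfloor-2\ge1 .
\]

Write $f\in V_{K+2}$ as a sum of functions of at most $K+2$ coordinates, and let $Jf$ be the same sum, regarded as an element of $L^2(\nu)$. The product of any two summands involves at most $2K+4\le k$ coordinates. Hence the sum has the same norm under $\nu$ as under $\mu$. It follows that $Jf$ does not depend on the chosen representation, and that $J:V_{K+2}\to L^2(\nu)$ is a linear isometry. We extend $J$ by zero on the orthogonal complement of $V_{K+2}$. If $u$ is bounded and additive, then $uV_j\subseteq V_{j+1}$ and
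\begin{equation}\label{eq:intertwine}
J(uf)=u\,Jf\qquad\text{for }f\in V_{K+1}.
\end{equation}

For a sequence $f$, let $f'(j)=f(j)-f(j+1)$. Define
\[
\phi(j)=\max\{1-j/K,\,0\}^2,\qquad\psi=\phi',\qquad\chi=\psi' .
\]
These three sequences vanish for $j\ge K$, and they satisfy $|\phi|\le1$, $|\psi|\le2/K$ and $|\chi|\le2/K^2$.

\begin{definition}[Signed coupling]
Let $T=J\,\phi(M):L^2(\mu)\to L^2(\nu)$.
\end{definition}

Since $\phi(0)=1$, $J1=1$ and $J$ is an isometry on $V_{K+2}$, we have
\begin{equation}\label{eq:marginals}
\|T\|\le1,\qquad T1=1,\qquad\ip1{Ta}=\E_\mu a .
\end{equation}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{lem:comm}
Let $u=\sum_iu_i(x_i)$ be additive, with $|u_i|\le2\pi$, $\E u_i=0$ and $\sum_i\E u_i^2\le v$. Put $D=u^2T-2uTu+Tu^2$. Then for all $a,b$ with $|a|,|b|\le1$,
\[
|\ip b{Da}|\le\frac{24}K\Big(v\,\|a\|\,\|b\|+\sqrt v\,\big(\|a\|+\|b\|\big)\Big).
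\]
\end{lemma}

\begin{proof}
The range of $\phi(M)$ lies in $V_{K-1}$. So \eqref{eq:intertwine} gives $D=J\,[u,[u,\phi(M)]]$, where the commutators act on $L^2(\mu)$. We first compute the double commutator, and then bound its terms.

\medskip
\noindent\textbf{Computing the commutator.} Let $v_i=\E u_i^2$. Since $E_iu_iE_i=0$, we can write
\[
u=P+P^*+B,\qquad P=\sum_iu_iE_i,\qquad B=\sum_i(I-E_i)u_i(I-E_i).
\]
The operator $B$ preserves each $H_j$, and $P$ maps $H_j$ into $H_{j+1}$. If $f=\sum_{|S|=j}f_S\in H_j$, then by Cauchy--Schwarz
\begin{equation}\label{eq:raise}
\|Pf\|^2=\sum_{|S|=j+1}\Big\|\sum_{i\in S}u_if_{S\setminus\{i\}}\Big\|^2
\le(j+1)\sum_{|S|=j+1}\sum_{i\in S}v_i\|f_{S\setminus\{i\}}\|^2\le(j+1)\,v\,\|f\|^2 .
\end{equation}
The images $PH_j$ are orthogonal, so $P$ has norm at most $\sqrt{2Kv}$ on $V_K$.

Because $P$ raises the degree by one and $B$ preserves it, every real sequence $f$ satisfies
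\[
[u,f(M)]=P\,f'(M)-f'(M)\,P^* .
\]
Let $G=[u,P]$, so that $[u,P^*]=-G^*$. Applying the last identity to $\phi$ and then to $\psi$, we obtain
\begin{equation}\label{eq:double}
[u,[u,\phi(M)]]=G\,\psi(M)+\psi(M)\,G^*+R,
\end{equation}
where
\[
R=P^2\chi(M)-2P\chi(M)P^*+\chi(M)(P^*)^2 .
\]
The sequence $\chi$ is supported on $j<K$. Therefore
\begin{equation}\label{eq:R}
\|R\|\le4\cdot2Kv\cdot\frac2{K^2}=\frac{16v}K .
\end{equation}

\medskip
\noindent\textbf{The terms containing $G$.} For $j\ne i$ the function $u_j$ commutes with $u_iE_i$. Hence
\[
G=\sum_iu_iW_i,\qquad W_i=u_iE_i-E_iu_i .
\]
Here $\|W_i\|\le2\sqrt{v_i}$ and $W_iV_j\subseteq V_{j+1}$. Let $N=\sum_iu_i^2$. For $f\in V_{K-1}$, \eqref{eq:intertwine} gives $JGf=\sum_iu_i\,JW_if$. By Cauchy--Schwarz,
\[
|\ip b{JGf}|\le\Big(\sum_i\|u_ib\|^2\Big)^{1/2}\Big(\sum_i\|W_if\|^2\Big)^{1/2}\le2\sqrt v\,\big\|\sqrt N\,b\big\|\,\|f\| .
\]
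In the same way, $|\ip{Gf}a|\le2\sqrt v\,\|\sqrt N\,a\|\,\|f\|$ for every $f\in L^2(\mu)$. We take $f=\psi(M)a$ in the first bound and $f=\psi(M)J^*b$ in the second. This yields
\begin{equation}\label{eq:G}
\big|\ip b{J(G\psi(M)+\psi(M)G^*)a}\big|\le\frac{4\sqrt v}K\Big(\|a\|\,\big\|\sqrt N\,b\big\|+\|b\|\,\big\|\sqrt N\,a\big\|\Big).
\end{equation}

Under both $\mu$ and $\nu$ the coordinates are pairwise independent. So under both measures $N$ has mean at most $v$ and variance at most $\sum_i\E u_i^4\le4\pi^2v$. Since $|b|\le1$,
\[
\big\|\sqrt N\,b\big\|^2\le v\|b\|^2+\E_\nu\big[|N-\E N|\,|b|\big]\le v\|b\|^2+2\pi\sqrt v\,\|b\|\le\big(\sqrt v\,\|b\|+\pi\big)^2 .
\]
The same holds for $a$. Substituting into \eqref{eq:G} and adding \eqref{eq:R}, we get
\[
|\ip b{Da}|\le\frac1K\Big(24\,v\,\|a\|\,\|b\|+4\pi\sqrt v\,\big(\|a\|+\|b\|\big)\Big).\qedhere
\]
\end{proof}

\section{A bound for separated sets}\label{sec:separated}

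We use the following random frequency. It is the FT-mollifier of \cite{DKN10} in one dimension, with a different bump function.

\begin{fact}\label{fact:bump}
There is a symmetric real random variable $\xi$ with $\E\xi^2=\pi^2$ such that $\E e^{\im\xi z}=0$ for all real $z$ with $|z|\ge1$.
\end{fact}

\begin{proof}
Let $\beta(z)=\sqrt2\cos(\pi z)$ for $|z|\le1/2$, and $\beta(z)=0$ otherwise. Its unitary Fourier transform $\hat\beta$ is real and even, and $\int\hat\beta^2=\int\beta^2=1$. Let $\xi$ have density $\hat\beta^2$. Its characteristic function is $\beta*\beta$, which vanishes for $|z|\ge1$. By Plancherel's theorem, $\E\xi^2=\int(d\beta/dz)^2=\pi^2$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $\ell$ be additive, let $t>0$, and let $|a|,|b|\le1$. Suppose that $|\ell(x)-\ell(y)|\ge t$ whenever $b(x)\ne0$ and $a(y)\ne0$. Then
\[
|\ip b{Ta}|\le\frac CK\Big(s(t)\,\|a\|\,\|b\|+\sqrt{s(t)}\,\big(\|a\|+\|b\|\big)\Big).
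\]
\end{lemma}

\begin{proof}
For real $\omega$ let $\Phi(\omega)=\ip{e^{-\im\omega\ell}b}{T(e^{-\im\omega\ell}a)}$. Our goal is to bound $\Phi(0)$.

\medskip
\noindent\textbf{The average of $\Phi$ vanishes.} We claim that $\E\,\Phi(\xi/t)=0$. Suppose first that $T$ is replaced by a rank-one operator $a\mapsto\ip{f_1}a\,f_2$. By Fubini's theorem the average equals
\[
\iint\overline{b(x)}\,f_2(x)\,\overline{f_1(y)}\,a(y)\;\E\,e^{\im\xi(\ell(x)-\ell(y))/t}\;d\nu(x)\,d\mu(y),
\]
and the integrand is identically zero by Fact~\ref{fact:bump}. So the claim holds for operators of finite rank. Since $L^2(\mu)$ is separable, $T$ is a strong limit of finite-rank contractions, and the claim follows by dominated convergence. As $\xi$ is symmetric, we conclude that
\begin{equation}\label{eq:secdiff}
\Phi(0)=-\tfrac12\,\E\big[\Phi(\xi/t)+\Phi(-\xi/t)-2\Phi(0)\big].
\end{equation}

\medskip
\noindent\textbf{Reducing modulo $2\pi$.} Fix a value of $\xi$ and put $\omega=\xi/t$. Let $\rho(z)\in(-\pi,\pi]$ be the representative of $z$ modulo $2\pi$, so that $\rho(z)^2\le\min\{\pi^2,z^2\}$. For each $i$, by averaging, there is a point $c_i\in\Omega_i$ such that the function
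\[
\theta_i(x_i)=\rho\big(\omega(\ell_i(x_i)-\ell_i(c_i))\big)
\]
satisfies
\[
\E\theta_i^2\le\E\,\rho(\omega\Delta_i)^2\le(\pi^2+\xi^2)\,\E\min\{1,\Delta_i^2/t^2\}.
\]
Let $u_i=\theta_i-\E\theta_i$ and $u=\sum_iu_i$. Then $u$ meets the hypotheses of Lemma~\ref{lem:comm} with $v=(\pi^2+\xi^2)s(t)$. Moreover, $\omega\ell-u$ is constant modulo $2\pi$ on all of $\Omega$, and hence under $\nu$ as well as under $\mu$.

\medskip
\noindent\textbf{Differentiating.} Let $\Psi(\tau)=\ip{e^{-\im\tau u}b}{T(e^{-\im\tau u}a)}$. The constant phase cancels, so $\Psi(\pm1)=\Phi(\pm\omega)$, and clearly $\Psi(0)=\Phi(0)$. With $D$ as in Lemma~\ref{lem:comm},
\[
\frac{d^2\Psi}{d\tau^2}=-\ip{e^{-\im\tau u}b}{D(e^{-\im\tau u}a)} .
\]
Multiplication by $e^{-\im\tau u}$ does not change $|a|$ or $|b|$. Therefore Lemma~\ref{lem:comm} gives
\[
|\Phi(\omega)+\Phi(-\omega)-2\Phi(0)|\le\sup_\tau\Big|\frac{d^2\Psi}{d\tau^2}\Big|\le\frac{24}K\Big(v\,\|a\|\,\|b\|+\sqrt v\,\big(\|a\|+\|b\|\big)\Big).
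\]
Finally $\E v=2\pi^2s(t)$ and $\E\sqrt v\le\pi\sqrt{2s(t)}$, so the lemma follows from \eqref{eq:secdiff}.
\end{proof}

\section{Cutting a single halfspace}\label{sec:one}

The goal of this section is the following analogue of Peres's theorem.

\begin{theorem}\label{thm:cut}
Let $h=\one[\ell\ge0]$ be a halfspace involving at most $r\ge1$ coordinates. Let $|a|,|b|\le1$, and suppose that one of $a,b$ is supported on $\{h=1\}$ and the other on $\{h=0\}$. Then
\[
|\ip b{Ta}|\le\frac{C\sqrt{\min\{r,K\}}}K .
\]
\end{theorem}

We first choose the scales. Let $L\ge0$ be the least integer with $4^L\ge\min\{s_0,K\}$. Since $s_0\le r$,
\begin{equation}\label{eq:L}
2^L\le2\sqrt{\min\{r,K\}} .
\end{equation}
For $0\le j<L$ we have $4^j<s_0$, so by continuity we can choose $t_j>0$ with $s(t_j)=4^j$. Monotonicity and \eqref{eq:doubling} imply $t_{j+1}\le t_j/2$. Define nested slabs
\[
B_{-1}=\Omega,\qquad B_j=\{|\ell|\le t_j\}\quad(0\le j<L).
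\]
By Fact~\ref{fact:esseen}, $\mu(B_j)\le C2^{-j}$ for $-1\le j<L$. We need the same anticoncentration bound under $\nu$, and the coupling itself provides it.

\begin{lemma}\label{lem:anti}
For $-1\le j<L$ we have $\nu(B_j)\le C2^{-j}$.
\end{lemma}

\begin{proof}
We may assume $j\ge0$. Let $\alpha=\sqrt{\nu(B_j)}$. Since $T1=1$,
\[
\alpha^2=\ip{\one_{B_j}}{T\one_{B_{j-1}}}+\sum_{i=0}^{j-1}\ip{\one_{B_j}}{T\one_{B_{i-1}\setminus B_i}} .
\]
The first term is at most $C2^{-j/2}\alpha$ in absolute value, because $\|T\|\le1$.

Now let $0\le i<j$. If $x\in B_j$ and $y\notin B_i$, then $|\ell(x)-\ell(y)|\ge t_i/2$. Also $s(t_i/2)\le4^{i+1}$ by \eqref{eq:doubling}. By Lemma~\ref{lem:sep}, the $i$th term of the sum has absolute value at most
\[
\frac CK\Big(4^i\,2^{-i/2}\alpha+2^i\big(2^{-i/2}+\alpha\big)\Big)\le\frac CK\Big(2^{3i/2}\alpha+2^{i/2}\Big).
\]
Summing over $i$ and using $K>4^j$, we find $\alpha^2\le C2^{-j/2}\alpha+C2^{-j}$. Hence $\alpha\le C2^{-j/2}$.
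\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
For $-1\le j<L$ put $a_j=a\one_{B_j}$ and $b_j=b\one_{B_j}$. By Fact~\ref{fact:esseen} and Lemma~\ref{lem:anti}, both have norm at most $C2^{-j/2}$. Telescoping gives
\begin{equation}\label{eq:telescope}
\ip b{Ta}=\ip{b_{L-1}}{Ta_{L-1}}+\sum_{j=0}^{L-1}\Big(\ip{b_{j-1}-b_j}{Ta_{j-1}}+\ip{b_j}{T(a_{j-1}-a_j)}\Big).
\end{equation}

\medskip
\noindent\textbf{The sum.} Consider either of the two inner products with index $j$. One of its two functions is supported on $\{|\ell|>t_j\}$, and the two supports lie on opposite sides of the halfspace. So Lemma~\ref{lem:sep} applies with $t=t_j$, and bounds the inner product by
\[
\frac CK\big(4^j\,2^{-j}+2^j\,2^{-j/2}\big)\le\frac{C2^j}K .
\]
The sum in \eqref{eq:telescope} is therefore at most $C2^L/K$ in absolute value.

\medskip
\noindent\textbf{The innermost slab.} If $4^L\ge K$, then $\|T\|\le1$ gives
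\[
|\ip{b_{L-1}}{Ta_{L-1}}|\le C2^{-L}\le C2^L/K .
\]
Otherwise $4^L\ge s_0$, so $s(t)\le4^L$ for every $t>0$. One of $a_{L-1},b_{L-1}$ is supported on $\{\ell<0\}$. Multiply that function by $\one[\ell\le-t]$. Lemma~\ref{lem:sep} then bounds the inner product by $C2^L/K$, uniformly in $t$. As $t\downarrow0$ the modified function converges in $L^2$ to the original one, so the same bound holds for $\ip{b_{L-1}}{Ta_{L-1}}$.

In both cases $|\ip b{Ta}|\le C2^L/K$, and \eqref{eq:L} finishes the proof.
\end{proof}

\section{Reduction to a single halfspace}\label{sec:many}

The next lemma is a union bound for signed couplings. It uses nothing about halfspaces. For a measurable $f:\Omega\to\{0,1\}$, let $\mathrm{cut}(f)$ be the supremum of $|\ip b{Ta}|$ over all $a,b$ with $|a|,|b|\le1$ such that one of them is supported on $\{f=1\}$ and the other on $\{f=0\}$.

\begin{lemma}\label{lem:union}
Let $f_1,\dots,f_m:\Omega\to\{0,1\}$ be measurable, let $g:\{0,1\}^m\to[0,1]$, and put $F=g(f_1,\dots,f_m)$. Then
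\[
|\E_\nu F-\E_\mu F|\le4\sum_{j=1}^m\mathrm{cut}(f_j).
\]
\end{lemma}

\begin{proof}
For $z\in\{0,1\}^m$ let $\one_z$ be the indicator of $\{(f_1,\dots,f_m)=z\}$. By \eqref{eq:marginals},
\begin{equation}\label{eq:pairs}
\E_\nu F-\E_\mu F=\ip F{T1}-\ip1{TF}=\sum_{z,z'}\big(g(z)-g(z')\big)\ip{\one_z}{T\one_{z'}} .
\end{equation}
The terms with $z=z'$ vanish. Group the others by the first index $j$ with $z_j\ne z'_j$, and by the value $e=z_j$.

Fix $j$ and $e$. Assign independent uniform signs to the strings in $\{0,1\}^{j-1}$, and let $\sigma(x)$ be the sign of the string $(f_1(x),\dots,f_{j-1}(x))$. The expected product of the signs of two strings is $1$ if they are equal and $0$ otherwise. So the contribution of the group $(j,e)$ to \eqref{eq:pairs} is exactly
\[
\E_\sigma\Big[\ip{\sigma F\one_{f_j=e}}{T(\sigma\one_{f_j\ne e})}-\ip{\sigma\one_{f_j=e}}{T(\sigma F\one_{f_j\ne e})}\Big].
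\]
For every choice of signs, both inner products are at most $\mathrm{cut}(f_j)$ in absolute value. Summing over $j$ and $e$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:cut} says that $\mathrm{cut}(h_j)\le C\sqrt{\min\{r_j,K\}}/K$. For $k\ge6$ we have $k/7\le K\le k$. Now apply Lemma~\ref{lem:union}.
\end{proof}

\begin{corollary}\label{cor:sandwich}
Let $F:\bits^n\to\{0,1\}$ be a function of $m$ halfspaces, and let $0<\eps<1$. There are polynomials $q_-,q_+$ of degree $O(m^2/\eps^2)$ such that $q_-\le F\le q_+$ on $\bits^n$ and $\E[q_+-q_-]\le\eps$ under the uniform distribution.
\end{corollary}

\begin{proof}
We use linear programming duality, as in \cite{Baz09}. The maximum of $\E_\nu F$ over $k$-wise independent $\nu$ equals the minimum of $\E q$ over polynomials $q\ge F$ of degree at most $k$. Apply this to $F$ and to $1-F$, with $k$ chosen so that the error in Theorem~\ref{thm:main} is at most $\eps/2$.
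\end{proof}

\section{Gaussian moment matching and optimality}\label{sec:further}

\subsection{Gaussian setting}

Theorem~\ref{thm:main} already covers $k$-wise independent Gaussians. For ordinary halfspaces a weaker hypothesis suffices.

\begin{theorem}\label{thm:gauss}
Let $\mu$ be the standard Gaussian measure on $\R^n$. Let $\nu$ be a probability measure under which every polynomial of degree at most $k$ has the same expectation as under $\mu$. If $h_j(x)=\one[\ip{w_j}x\ge\theta_j]$ for $1\le j\le m$, and $g:\{0,1\}^m\to[0,1]$, then
\[
\big|\E_\nu\,g(h_1,\dots,h_m)-\E_\mu\,g(h_1,\dots,h_m)\big|\le\frac{Cm}{\sqrt k}.
\]
\end{theorem}

\begin{proof}
Again assume $k\ge6$. Now let $H_j$ be the span of the Hermite polynomials of total degree $j$, so that $V_j$ is the space of polynomials of degree at most $j$. Let $J$ evaluate a polynomial of $V_{K+2}$ under $\nu$. It is an isometry by moment matching, and \eqref{eq:intertwine} holds for linear $u$. Define $T=J\phi(M)$ as before, so that \eqref{eq:marginals} holds.

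Let $\ell(x)=\ip wx-\theta$ with $\|w\|_2=1$. In place of \eqref{eq:s} we use $s(t)=1/t^2$, with $s_0=r=\infty$. This function satisfies \eqref{eq:doubling}, and Fact~\ref{fact:esseen} holds because $\mu(|\ell|\le t)\le t$. The proofs in Sections~\ref{sec:one} and~\ref{sec:many} use only these facts, \eqref{eq:marginals}, and Lemma~\ref{lem:sep}. So it remains to verify Lemma~\ref{lem:sep}.

Equation~\eqref{eq:secdiff} is unchanged. For a fixed $\omega=\xi/t$ we take $u=\omega\ip wx$, with no reduction modulo $2\pi$. On polynomials we have $u=P+P^*$, where $P^*=\omega\,\partial_w$. The operator $P$ maps $H_j$ to $H_{j+1}$ with norm $|\omega|\sqrt{j+1}$, which is \eqref{eq:raise} with $v=\omega^2$. Also $G=[P^*,P]=\omega^2I$. Thus \eqref{eq:double} and \eqref{eq:R} give
\[
\|Da\|\le\frac{20\,\omega^2}K\,\|a\|
\]
for every polynomial $a$. The same bound holds for bounded $a$, since $Da$ depends only on the projection of $a$ onto $V_{K+1}$.

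The function $u^2$ is square-integrable under both $\mu$ and $\nu$. So $\Psi$ is twice continuously differentiable, with the same second derivative as before. Averaging over $\xi$ in \eqref{eq:secdiff}, we obtain $|\ip b{Ta}|\le10\pi^2s(t)\|a\|\|b\|/K$, as required.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

For completeness we record the standard example showing that Theorem~\ref{thm:main} is tight.

\begin{theorem}
There is an absolute constant $c>0$ such that the following holds for all $m,k\ge1$ and $n>k$. Some $k$-wise independent distribution on $\bits^n$ has error at least $c\min\{1,m/\sqrt k\}$ on some function of $m$ halfspaces.
\end{theorem}

\begin{proof}
By padding with independent bits, we may assume $n=k+1$. Let $|x|$ be the number of coordinates equal to $-1$, and let $\nu$ be uniform on the points with $|x|$ even. Then $\nu$ is $k$-wise independent, and for $0\le j\le n$,
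\[
\nu(|x|=j)-\mu(|x|=j)=(-1)^j\,2^{-n}\binom nj .
\]
For $m=1$, take the halfspace $|x|\le\lfloor k/2\rfloor$. Its error is $2^{-n}\binom k{\lfloor k/2\rfloor}=\Omega(1/\sqrt k)$.

For $m\ge2$, take the $\min\{m-1,\lfloor\sqrt n\rfloor\}$ consecutive levels closest to $n/2$. Each has probability $\Omega(1/\sqrt n)$ under $\mu$, and each is determined by the values of at most $m$ fixed thresholds of $|x|$. Accept the even levels among them or accept the odd levels among them, whichever have more mass under $\mu$. The resulting test has error $\Omega(\min\{1,m/\sqrt k\})$.
\end{proof}

The tests in this proof are linear combinations of their halfspaces. So the bound is already tight for depth-two threshold circuits.

\appendix
\section{Esseen's inequality}\label{sec:esseen}

We recall the classical proof of Fact~\ref{fact:esseen}. By scaling we may take $t=1$, and we write $s=s(1)$. The function
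\[
\int_{-1}^1(1-|\omega|)\,e^{\im\omega z}\,d\omega=\Big(\frac{\sin(z/2)}{z/2}\Big)^2
\]
is nonnegative, and it is at least $1/2$ for $|z|\le1$. Hence
\[
\mu(|\ell|\le1)\le2\int_{-1}^1\big|\E_\mu e^{\im\omega\ell}\big|\,d\omega .
\]

Let $\Lambda$ be the sum of the laws of the $\Delta_i$, and let $\lambda(dz)=\min\{1,z^2\}\,\Lambda(dz)/s$. This is a probability measure on $\R\setminus\{0\}$. We have
\[
|\E e^{\im\omega\ell_i}|^2=\E\cos(\omega\Delta_i)\le\exp\big(-\E[1-\cos(\omega\Delta_i)]\big).
\]
Multiplying over $i$ and applying Jensen's inequality,
\[
\big|\E_\mu e^{\im\omega\ell}\big|\le\exp\Big(-\frac12\int(1-\cos\omega z)\,\Lambda(dz)\Big)
\le\int\exp\Big(-\frac s2\cdot\frac{1-\cos\omega z}{\min\{1,z^2\}}\Big)\,\lambda(dz).
\]

It suffices to show that, for each fixed $z\ne0$, the last integrand has integral $O(1/\sqrt s)$ over $\omega\in[-1,1]$. Recall that $1-\cos\theta\ge2\theta^2/\pi^2$ for $|\theta|\le\pi$. If $|z|\le1$, the integrand is at most $e^{-s\omega^2/\pi^2}$. If $|z|>1$, substitute $\theta=\omega z$. The range of $\theta$ is covered by at most $2|z|$ intervals of length $2\pi$, so the integral is at most $2\int_\R e^{-s\theta^2/\pi^2}\,d\theta$. In both cases the integral is $O(1/\sqrt s)$. \qed

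\end{document}
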